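\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Finite-time blowup for equivariant biharmonic map heat flow]{Finite-time blowup for critical equivariant biharmonic and polyharmonic map heat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the extrinsic biharmonic map heat flow from $B^4$ into $S^4$ blows up in finite time for every $O(4)$-equivariant initial map whose boundary angle exceeds $\pi$ and whose normal derivative vanishes.
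Previously, blowup in finite or infinite time was known above an unspecified threshold.
The value $\pi$ is optimal: an equivariant biharmonic map exists exactly when the angle is less than $\pi$, and a global smooth equivariant flow exists exactly when it is at most $\pi$.
We also treat arbitrary normal derivatives, and we show that the global existence theorem of Chang and Ding fails for the biharmonic flow.
Finally, we prove that finite-time blowup occurs for the polyharmonic map heat flow from $B^{2m}$ into $S^{2m}$ for every $m\ge2$.

\medskip
\noindent\textbf{Mathematics Subject Classification}\hspace{1ex}
58E20 $\cdot$ 35K35 $\cdot$ 35K55 $\cdot$ 35B44 $\cdot$ 35J40
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns singularities of higher-order map heat flows into spheres in the critical dimension. We begin with the equations.

Let $m\ge2$ and let $B$ be the unit ball of $\R^{2m}$. For $u:B\to S^{2m}\subset\R^{2m+1}$, the extrinsic $m$-energy is
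\[
E_m(u)=\int_B|\nabla^mu|^2\,dx,
\]
where $\nabla^m=\Delta^{m/2}$ for even $m$ and $\nabla^m=D\Delta^{(m-1)/2}$ for odd $m$. Let $\tau(u)$ be the part of $-(-\Delta)^mu$ tangent to the sphere. Maps with $\tau(u)=0$ are called polyharmonic, or biharmonic if $m=2$. The corresponding heat flow is
\begin{equation}\label{flow}
\p_tu=\tau(u),\qquad u(0,\cdot)=u_0,\qquad D^ju=D^ju_0\ \text{ on }\p B\text{ for }j<m.
\end{equation}
Initial maps are smooth. Solutions are smooth on $(0,T)\times\overline B$ and attain $u_0$ in $H^m\cap C^0$. The flow \emph{blows up in finite time} if the maximal such $T$ is finite, and is \emph{global} otherwise.

We work with $O(2m)$-equivariant maps, that is, maps
\[
u(x)=\Upsilon(\psi)(x)=\Big(\frac{x}{|x|}\sin\psi(|x|),\ \cos\psi(|x|)\Big),
\]
and we always normalize $\psi(0)=0$. When $m=2$, we call $(\alpha,\beta)=(\psi(1),\p_r\psi(1))$ the \emph{boundary data} of $u$. They are preserved by the flow.

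For the harmonic map heat flow from $B^2$ into $S^2$, Chang, Ding, and Ye \cite{CDY} proved finite-time blowup when $|\psi_0(1)|>\pi$, and Chang and Ding \cite{CD} proved global existence when $|\psi_0|\le\pi$. Both proofs use the comparison principle, which \eqref{flow} lacks. For $m=2$, Cooper \cite[Theorem 1.4]{Co} showed that there is a constant $K$ such that no equivariant biharmonic map has boundary data $(\alpha,0)$ with $|\alpha|\ge K$. The flow with such data therefore blows up, in finite or in infinite time. Liu and Yin \cite{LY}, building on \cite{CL,QT}, obtained finite-time blowup of the biharmonic flow into certain connected sums with a torus. Finite-time blowup for biharmonic and polyharmonic flows into spheres is posed as an open question in \cite{Co}, and we know of no later solution.

Our first result shows that the best constant in Cooper's theorem is $K=\pi$. It also replaces nonexistence by an inequality valid for all equivariant maps.

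\begin{theorem}\label{ThmStatic}
Let $m=2$. Every $u=\Upsilon(\psi)\in C^\infty(\overline B;S^4)$ satisfies
\begin{equation}\label{main}
|\psi(r)|\le\pi+r^{5/4}\max\big\{3\|\tau(u)\|_{L^2(B)},\ 4|\p_r\psi(1)|\big\}\quad\text{for }0\le r\le1.
\end{equation}
An equivariant biharmonic map with boundary data $(\alpha,0)$ exists if and only if $|\alpha|<\pi$.
\end{theorem}

Our main result is the biharmonic counterpart of the theorem of Chang, Ding, and Ye, with the optimal range.

\begin{theorem}\label{ThmFlow}
Let $m=2$.
\begin{enumerate}
\item If $|\alpha|>\pi+4|\beta|$, then the flow from every equivariant $u_0$ with boundary data $(\alpha,\beta)$ blows up at a time
\[
T\le\frac{9\,E_2(u_0)}{2(|\alpha|-\pi)^2}.
\]
\item There is a global equivariant solution with boundary data $(\pi,0)$. It satisfies $\|Du(t)\|_{L^\infty}\ge ce^{ct}$ for some $c>0$.
\end{enumerate}
In particular, a global equivariant solution with boundary data $(\alpha,0)$ exists if and only if $|\alpha|\le\pi$.
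\end{theorem}

For general $\beta$, let $\cS\subset\R^2$ be the set of boundary data of smooth equivariant biharmonic maps. Data in $\cS$ carry a stationary solution, so the next criterion is sharp except on the boundary of $\cS$.

\begin{theorem}\label{ThmClosure}
Let $m=2$. If $(\alpha,\beta)\notin\overline\cS$, then every equivariant solution with boundary data $(\alpha,\beta)$ blows up in finite time.
\end{theorem}

The theorem of Chang and Ding, on the other hand, does not carry over.

\begin{theorem}\label{ThmCD}
Let $m=2$. There are initial maps $\Upsilon(\psi_0)$ with $0\le\psi_0<\pi$ on $[0,1]$ and $\p_r\psi_0(1)=0$ from which the flow blows up in finite time.
\end{theorem}

Our last result answers the question of \cite{Co} in every order. The constant $(2m)!\,|S^{2m}|$ in its statement is the energy of the inverse stereographic projection.

\begin{theorem}\label{ThmPoly}
For every $m\ge2$ there are $\delta,C>0$ with the following property. Let $\pi<\alpha\le\pi+\delta$, and let $u_0=\Upsilon(\psi_0)$ satisfy
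\[
\psi_0(1)=\alpha,\qquad \p_r^j\psi_0(1)=0\ \text{ for }1\le j<m,\qquad E_m(u_0)\le(2m)!\,|S^{2m}|+\delta.
\]
Then the flow from $u_0$ blows up at a time $T\le C(\alpha-\pi)^{-2}$. Such initial maps exist for each of these $\alpha$.
\end{theorem}

For $m\ge3$ we do not know whether the upper bounds on $\alpha$ and on the energy can be removed. We also do not determine the rate of finite-time blowup.

Several of our ideas have precedents. Theorem \ref{ThmStatic} comes from a gradient bound in the spirit of Modica \cite{Mo}. The observation that a global flow must produce almost critical maps, which one can try to rule out, underlies \cite{CL,LY,QT}. Lemma \ref{NeckLem} is a balancing condition between a bubble and the rest of the map. For harmonic maps, related conditions appear in Topping's repulsion estimate \cite{To} and in Yin's refined neck analysis \cite{Yi}. Recently, Kim \cite{Ki} used modulation analysis in place of the maximum principle to exclude bubble trees for the $1$-equivariant harmonic map heat flow on $\R^2$, and deduced finite-time blowup when the angle changes by at least $2\pi$. Part (2) of Theorem \ref{ThmFlow} uses a Dirichlet quotient, as in the logarithmic convexity method \cite{AN}. Exponential concentration of this kind is known for the critical semilinear heat equation in a three-dimensional ball \cite{GK}.

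The paper is organized as follows. Section \ref{ReductionSect} contains the symmetry reduction. In Section \ref{GradientSect} we prove Theorem \ref{ThmStatic} and part (1) of Theorem \ref{ThmFlow}. Section \ref{NeckSect} treats necks and Theorem \ref{ThmClosure}. Section \ref{BubbleSect} treats maps close to one bubble and Theorem \ref{ThmPoly}. The remaining statements are proved in Section \ref{ThresholdSect}. Three technical proofs are deferred to an appendix.

{\bf Notation.}
A prime denotes $\p_s$. The letter $C$ denotes a positive constant which may change from line to line. When a sequence is under discussion, $C$ may depend on the sequence but not on its index. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-1,\infty)$.

\section{The symmetry reduction}\label{ReductionSect}

The system \eqref{flow} is semilinear parabolic, and short-time existence and uniqueness are standard; see \cite{Ga} for closed domains and \cite{HLLW} for the Dirichlet problem with $m=2$. Uniqueness implies that equivariance is preserved \cite[Lemma 2.1]{Co}. In Section \ref{ThresholdSect} we need the following consequence of \cite[Theorems 1.1 and 2.2]{HLLW}. There is $\eps_0>0$ such that, if $m=2$ and the flow blows up at $T<\infty$, then
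\begin{equation}\label{concentration}
\int_{B\cap B(x_k,r_k)}|\Delta u(t_k)|^2\,dx\ge\eps_0\quad\text{for some }t_k\nearrow T,\ x_k\in\overline B,\ r_k\to0.
\end{equation}

If $u=\Upsilon(\psi)$ is smooth on $\overline B$, we call $\phi(s)=\psi(e^s)$, $s\le0$, its \emph{profile}. Since $\psi$ extends to a smooth odd function, $\phi=ae^s+O(e^{3s})$ as $s\to-\infty$, and this expansion may be differentiated. By the \emph{jet} of a function we mean the vector of its derivatives of orders $0,\dots,2m-1$.

On the product of a radial function and a spherical harmonic of degree $k$, the operator $r^{2m}(-\Delta)^m$ acts as
\[
P_k=\prod_{j=0}^{m-1}\big(-\p_s^2+(k+2j)^2\big)=\sum_{j=0}^mc_{kj}(-\p_s^2)^j .
\]
Here $c_{00}=0$ and all other coefficients are positive. We set
\begin{gather*}
\cP_k(f,g)=\sum_jc_{kj}\int f^{(j)}g^{(j)}\,ds,\qquad
E(\phi)=\tfrac12\cP_1(\sin\phi,\sin\phi)+\tfrac12\cP_0(\cos\phi,\cos\phi),\\
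\T(\phi)=\cos\phi\,P_1(\sin\phi)-\sin\phi\,P_0(\cos\phi),\qquad \tau=-e^{-2ms}\T(\phi).
\end{gather*}
The integrals are over the domain of the functions, and $E(\phi;I)$ denotes the energy on an interval $I$. Let $\cH=L^2((-\infty,0);e^{2ms}ds)$, with inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$. Then $\|\tau(u)\|_{L^2(B)}^2=|S^{2m-1}|\,\|\tau\|^2$, and along the flow
\begin{equation}\label{dissipation}
\p_t\phi=\tau,\qquad \frac{d}{dt}E(\phi)=-\|\tau\|^2 .
\end{equation}
The difference $E_m(u)-2|S^{2m-1}|E(\phi)$ is a boundary term involving derivatives of order less than $m$. If $\phi^{(j)}(0)=0$ for $1\le j<m$, it is a fixed multiple of $\sin^2\phi(0)$.

\begin{lemma}\label{LocalLem}
On an interval $I$ of length one, $\|\phi'\|_{H^{2m-1}(I)}$ is bounded in terms of $E(\phi;I)$ and $\|\T(\phi)\|_{L^2(I)}$. If $\T(\phi)=0$ and $E(\phi)<\infty$ on a half-line, then the jet of $\phi$ tends to $(j\pi,0,\dots,0)$ at the infinite end, for some $j\in\Z$.
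\end{lemma}

The proof is in the Appendix.

Since $P_k$ is even and has constant coefficients, $f'P_kf=(h_k[f])'$ for a quadratic form $h_k$ in the jet of $f$. As $c_{00}=0$, the form $h_0$ involves only derivatives of $f$. Thus
\[
H=h_1[\sin\phi]+h_0[\cos\phi]\quad\text{satisfies}\quad H'=\phi'\,\T(\phi).
\]
This is the Pohozaev identity. For a profile, $H\to0$ as $s\to-\infty$. Since $m\ge2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{flux}
|H(s)|\le\|\tau\|\Big(\int_{-\infty}^se^{4t}\phi'(t)^2\,dt\Big)^{1/2}.
\end{equation}

Finally, we write $Q(s)=2\arctan e^s$ for the inverse stereographic projection, and $Q_l=Q(\cdot-l)$.

\section{A gradient estimate and finite-time blowup}\label{GradientSect}

In this section $m=2$. Writing $p=\phi'$, we have
\begin{align}
\T(\phi)&=\phi''''-(10-6\sin^2\phi+6p^2)\phi''+(9+6p^2)\sin\phi\cos\phi,\label{ode}\\
H&=p\phi'''-\tfrac12(\phi'')^2-(5-3\sin^2\phi)p^2-\tfrac32p^4+\tfrac92\sin^2\phi.\label{ham}
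\end{align}

\subsection*{Strategy}
The quantity
\[
A=p^2-\sin^2\phi
\]
measures the failure of conformality. Although \eqref{ode} has no maximum principle, \eqref{ham} is a second-order equation for $A$, and it does have one. If $A\le0$, then $\phi$ cannot reach $\pi$. When $\tau\ne0$ we aim for $|p|\le|\sin\phi|+Ke^{\theta s}$. An exponent $\theta>1$ is needed to beat the linear growth away from $\phi=\pi$, and we take $\theta=5/4$.

\begin{lemma}\label{TouchLem}
Suppose that $A(s_0)>0$ and that $e^{-\theta s}A/|p|$ has an interior local maximum at $s_0$. Then $\frac{31}{32}A(s_0)\le2|H(s_0)|$.
\end{lemma}

This is a computation, which we carry out in the Appendix.

\begin{lemma}\label{GradLem}
Every profile satisfies
\[
|\phi'|\le|\sin\phi|+\max\{3\|\tau\|,|\phi'(0)|\}\,e^{5s/4}.
\]
\end{lemma}

\begin{proof}
Let $G=A/|p|$ where $A>0$, and $G=0$ elsewhere. Then $G$ is continuous and $G\le|p|\le|\sin\phi|+G$. Recall that $\phi=ae^s+O(e^{3s})$. If $a\ne0$ then $A=O(e^{4s})$, and if $a=0$ then $p=O(e^{3s})$. In both cases $G=O(e^{3s})$. Hence $e^{-\theta s}G$ attains its maximum $K$ at some $s_0\le0$, and
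\begin{equation}\label{Kbound}
|p|\le|\sin\phi|+Ke^{\theta s}.
\end{equation}
If $s_0=0$, then $K\le|\phi'(0)|$. So suppose that $s_0<0$ and $K>0$. We put $p_0=|p(s_0)|$ and $\rho=A(s_0)/p_0^2\in(0,1]$, so that
\[
Ke^{\theta s_0}=\rho p_0,\qquad|\sin\phi(s_0)|=\sqrt{1-\rho}\,p_0 .
\]
By \eqref{Kbound}, $(e^s|\sin\phi|)'\ge-Ke^{9s/4}$ almost everywhere. Integrating from $s\le s_0$ to $s_0$ and using \eqref{Kbound} again, we obtain
\[
|p(s)|\le\big(\sqrt{1-\rho}+\tfrac49\rho+\rho\big)p_0e^{s_0-s}\le2p_0e^{s_0-s}.
\]
Now \eqref{flux} gives $|H(s_0)|\le\sqrt2\,\|\tau\|p_0e^{2s_0}$. Since $A(s_0)=Ke^{\theta s_0}p_0$, Lemma \ref{TouchLem} yields
\[
K\le\frac{64\sqrt2}{31}\|\tau\|e^{3s_0/4}\le3\|\tau\|.\qedhere
\]
\end{proof}

For existence statements we use three facts from \cite{Co} about the unstable manifold $W^u(0)$ of the equation $\T(\phi)=0$.
\begin{itemize}
\item[(C1)] The restriction of an orbit in $W^u(0)$ to a half-line $(-\infty,s_1]$ is, after translation, the profile of a smooth biharmonic map \cite[Section 5]{Co}.
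\item[(C2)] A non-trivial orbit in $W^u(0)$ is a translate of $\pm Q$ or blows up at a finite value of $s$ \cite[Theorem 3.2]{Co}.
\item[(C3)] Let $\phi$ be such an orbit, and let $X$ be $\phi-Q$ or $Q-\phi$. If the inequalities $X\ge0$, $X'\ge0$, $X''\ge2X$, $X'''\ge2X'$, $X''>0$ hold at one point, then they hold at all later points \cite[Lemma 4.4]{Co}.
\end{itemize}
The unstable exponents at the origin are $1$ and $3$. So $W^u(0)$ is locally a graph over $(\phi,\phi')$, tangent to the plane $\phi''=4\phi'-3\phi$, $\phi'''=13\phi'-12\phi$. Fix $s_0$ very negative. For $\xi\in[0,2]$, let $\phi_\xi$ be the orbit through the point of this graph with
\[
\phi_\xi(s_0)=Q(s_0),\qquad \phi_\xi'(s_0)=\xi Q'(s_0).
\]
Then $\phi_1=Q$. For $\xi\ne1$, the jet of $\phi_\xi-Q$ at $s_0$ is $(\xi-1)Q'(s_0)(0,1,b_2,b_3)$, with $b_2$ close to $4$ and $b_3$ close to $13$. So $\phi_\xi$ blows up by (C2), and by (C3)
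\begin{equation}\label{order}
(\xi-1)(\phi_\xi-Q)\ge0\quad\text{and}\quad(\xi-1)(\phi_\xi'-Q')\ge0\quad\text{for }s\ge s_0 .
\end{equation}

\subsection*{Proof of Theorem \ref{ThmStatic}}
Let $K=\max\{3\|\tau\|,|\phi'(0)|\}$. Where $v=|\phi|-\pi$ is positive, Lemma \ref{GradLem} gives $(e^{-s}v)'\le Ke^{s/4}$. Every component of $\{v>0\}$ begins at a zero of $v$, so $v\le4Ke^{5s/4}$. Since $\|\tau(u)\|_{L^2(B)}=\sqrt2\,\pi\|\tau\|\ge4\|\tau\|$, this proves \eqref{main}.

If $\tau=0$ and $\phi'(0)=0$, then $|\phi'|\le|\sin\phi|$. By Gronwall's inequality, $\phi$ would be constant if it took the value $\pm\pi$. Hence $|\alpha|<\pi$.

Conversely, let $0\le\xi<1$. As long as $\phi_\xi'\ge0$, \eqref{order} gives $Q(s_0)\le\phi_\xi<\pi$ and $\phi_\xi'\le1$. During this time $\T(\phi_\xi)=0$ is a linear equation for $\phi_\xi''$ with bounded coefficients, so blowup cannot occur. Hence $\phi_\xi'$ has a first zero $s(\xi)\ge s_0$. At this zero $H=0$ gives $(\phi_\xi'')^2=9\sin^2\phi_\xi>0$. Thus $\phi_\xi''(s(\xi))<0$, where for $\xi=0$ the sign is read off from the tangent plane. It follows that $\phi_\xi(s(\xi))$ is continuous on $[0,1)$. It equals $Q(s_0)$ at $\xi=0$, and it tends to $\pi$ as $\xi\to1$ by continuous dependence. Since $Q(s_0)$ is as small as we like, (C1) shows that $(\alpha,0)\in\cS$ for $0<\alpha<\pi$. The constant map and the symmetry $\phi\mapsto-\phi$ give the remaining values.\qed

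\subsection*{Proof of Theorem \ref{ThmFlow}, part (1)}
Since $|\alpha|-\pi>4|\beta|$, inequality \eqref{main} at $r=1$ gives $3\|\p_tu\|_{L^2(B)}\ge|\alpha|-\pi$ for every $t\in(0,T)$. Therefore
\[
E_2(u_0)\ge2\int_0^T\|\p_tu\|_{L^2(B)}^2\,dt\ge\tfrac29\,T(|\alpha|-\pi)^2,
\]
which is the stated bound.\qed

\section{The neck between a bubble and the boundary}\label{NeckSect}

We return to general $m\ge2$. From now on $v=\phi-\pi$, and $V$ is the jet of $v$. We write
\[
V=\sum_\nu y_\nu\,(1,\nu,\dots,\nu^{2m-1}),\qquad\nu\in\{\pm1,\pm3,\dots,\pm(2m-1)\}.
\]
For $|V|\le1$ we have $\T(\phi)=P_1v+O(|V|^3)$ and $H=h_1[v]+O(|V|^4)$. The form $h_1$ is constant along solutions of $P_1v=0$. Hence there are constants $\kappa_\nu$ with
\begin{equation}\label{normal}
y_\nu'=\nu y_\nu+O(|V|^3+|\T(\phi)|),\qquad H=\sum_{\nu>0}\kappa_\nu y_\nu y_{-\nu}+O(|V|^4).
\end{equation}
The top derivative enters $h_1[v]$ only through the term $(-1)^mv'v^{(2m-1)}$. So the jet of $e^s$ is not in the kernel of the associated bilinear form, which means that $\kappa_1\ne0$.

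A bubble at scale $\lambda$ has the tail $-2\lambda e^{-s}$. By \eqref{normal}, a term $e^s$ in the neck would then force $H\ne0$. The next lemma uses \eqref{flux} to show that this term is absent.

\begin{lemma}\label{NeckLem}
There is $\delta_0=\delta_0(m)\in(0,1)$ with the following property. Let $\phi_k$ be profiles for which $\sup|\phi_k'|$ and $\|\tau_k\|$ are bounded. Suppose that, for some $l_k\to-\infty$, $R\in\R$ and $\iota=\pm1$,
\[
|V_k|\le\delta_0\ \text{ on }[l_k+R,0],\qquad v_k(l_k+\cdot)\to\iota(Q-\pi)\ \text{ in }C^{2m-1}_{\rm loc}(\R).
\]
Put $\lambda_k=e^{l_k}$ and $\mu_k=\lambda_k+|V_k(0)|+\|\tau_k\|$. Then
\begin{equation}\label{neck1}
|V_k(s)|\le C(\lambda_ke^{-s}+\mu_ke^s)\quad\text{on }[l_k+R,0],
\end{equation}
and, for every $s\le0$ and $0\le j<2m$,
\begin{equation}\label{neck2}
\limsup_{k\to\infty}\mu_k^{-1}\big|\p_s^j(v_k+2\iota\lambda_ke^{-s})\big|\le Ce^{2s}.
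\end{equation}
\end{lemma}

\begin{proof}
We drop the index $k$, and set $x=\lambda e^{-s}$ and $X=\mu e^s$. Both are bounded on $[l+R,0]$. By the definition of $\|\tau\|$,
\begin{equation}\label{forcing}
\|\T(\phi)\|_{L^1(s-1,s)}\le\mu e^{2s}.
\end{equation}
We solve the equations \eqref{normal} from $s=0$ for $\nu>0$, and from $s=l+R$ for $\nu<0$. This gives
\[
|V(s)|\le C(x+X)+C_0\int_{l+R}^0e^{-|s-t|}|V(t)|^3\,dt,
\]
where $C_0$ depends only on $m$. The weight $\omega=\sqrt x+\sqrt X$ satisfies $\int e^{-|s-t|}\omega(t)\,dt\le4\omega(s)$. If $8C_0\delta_0^2\le1$, taking the supremum of $|V|/\omega$ yields $|V|\le C\omega$. Inserting this in the integral proves \eqref{neck1}.

Now $|V|^3\le C(x^3+\mu e^{2s})$. So \eqref{normal} and \eqref{forcing} give
\begin{equation}\label{high}
|y_\nu|\le C(x^2+\mu e^{2s})\quad\text{for }|\nu|\ge3,
\end{equation}
and, for $l+R\le s_1\le s_2\le0$,
\begin{equation}\label{low}
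\begin{aligned}
\big|e^{s_2}y_{-1}(s_2)-e^{s_1}y_{-1}(s_1)\big|&\le C(\lambda^3e^{-2s_1}+\mu e^{3s_2}),\\
\big|e^{-s_2}y_{1}(s_2)-e^{-s_1}y_{1}(s_1)\big|&\le C(\lambda^3e^{-4s_1}+\mu e^{s_2}).
\end{aligned}
\end{equation}

Define $s_*$ by $e^{s_*}=\lambda^{1/2}\mu^{-1/4}$. Since $\lambda\le\mu\le C$, we have $e^{s_*}\le\lambda^{1/4}$ and $s_*-l\to\infty$. We use the first line of \eqref{low} with $s_1=l+L$ and $s_2=s_*$, divide by $\lambda$, and let $k\to\infty$ and then $L\to\infty$. As $Q-\pi=-2e^{-s}+O(e^{-3s})$ for $s\to\infty$, we find
\begin{equation}\label{tail}
e^{s_*}y_{-1}(s_*)=(-2\iota+o(1))\lambda .
\end{equation}
Next, \eqref{flux}, \eqref{neck1} and the bound on $\phi'$ give
\[
|H(s_*)|\le C\mu\,(\lambda^2+\lambda e^{s_*}+\mu e^{3s_*})\le C\mu\lambda^{5/4}.
\]
At $s_*$ we have $x^2=\mu e^{2s}=\lambda\mu^{1/2}$ and $X\le Cx$. Hence \eqref{normal} and \eqref{high} give
\[
H(s_*)=\kappa_1y_1(s_*)y_{-1}(s_*)+O(\lambda^2\mu).
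\]
Together with \eqref{tail}, this shows that $e^{-s_*}y_1(s_*)=o(\mu)$.

Finally, we fix $s$ and use \eqref{low} with $s_1=s_*$ and $s_2=s$. Since $\lambda^3e^{-4s_*}=\lambda\mu$, both $|y_1(s)|$ and $|y_{-1}(s)+2\iota\lambda e^{-s}|$ are at most $C\mu e^{2s}+o(\mu)$. By \eqref{high}, so are the other modes. This is \eqref{neck2}.
\end{proof}

\subsection*{Proof of Theorem \ref{ThmClosure}}
Let $m=2$. By the strong unstable manifold theorem, the solutions of $\T(\phi)=0$ with $V=O(e^{2s})$ as $s\to-\infty$ are the constant $\pi$ and the translates of $\pi\pm\zeta$, where $\zeta\sim e^{3s}$. Let $\Gamma\subset\R^2$ be the set of all values of $(\phi,\phi')$ along these solutions.

We claim that $\Gamma\subset\overline\cS$. Let $\xi_k\to1$ with $\xi_k\ne1$. The orbits $\phi_{\xi_k}$ follow $Q$ into the set $\{|V|<\delta_0\}$. Since they blow up, they leave this set at a first time $s_k$, and $s_k\to\infty$. We apply Lemma \ref{NeckLem} to $\phi_{\xi_k}(s_k+\cdot)$, with $l_k=-s_k$. A subsequence converges to a solution with $|V(0)|=\delta_0$ and $V=O(e^{2s})$, that is, to a translate of $\pi\pm\zeta$. By \eqref{order}, the sign is that of $\xi_k-1$, so both signs occur. Continuous dependence and (C1) prove the claim.

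Now suppose that a solution with boundary data $(\alpha,\beta)$ is global. By \eqref{dissipation}, there are times at which its profiles $\phi_k$ have bounded energy and $\|\tau_k\|\to0$. By Lemma \ref{LocalLem}, a subsequence converges in $C^3_{\rm loc}((-\infty,0])$ to a finite-energy solution $\phi_\infty$ of $\T=0$, with $\phi_\infty(-\infty)=j\pi$. Inequality \eqref{main} gives $|j|\le1$. If $j=0$, then $(\alpha,\beta)\in\cS$ by (C1). Since $\cS=-\cS$, it remains to consider $j=1$.

Choose $s_1\le0$ with $|V_\infty|<\delta_0$ on $(-\infty,s_1]$. Since $\phi_k(-\infty)=0$, there is a last point $l_k<s_1$ at which $|V_k|=\delta_0$, and $l_k\to-\infty$. A subsequence of $\phi_k(l_k+\cdot)$ converges to a non-constant finite-energy solution on $\R$ which tends to $\pi$ at $+\infty$. By Lemma \ref{LocalLem}, (C2), and the $\pi$-periodicity of \eqref{ode}, this solution is a translate of $\pi\pm(Q-\pi)$. After adding a constant to $l_k$, we may apply Lemma \ref{NeckLem} to the profiles $\phi_k(s_1+\cdot)$. It gives $V_\infty=O(e^{2s})$. Hence $(\alpha,\beta)\in\Gamma\subset\overline\cS$.\qed

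\section{Polyharmonic flows near one bubble}\label{BubbleSect}

Let $m\ge2$. Let $E_*$ be the energy of $Q$ on $\R$, and put $\cE=E(\phi)-E_*$.

\begin{lemma}\label{HerschLem}
We have $2|S^{2m-1}|E_*=(2m)!\,|S^{2m}|$, and $\cE\ge0$ for all $\phi\in Q+H^m(\R)$. If $\cE$ is small, then $\|\phi-Q_l\|_{H^m(\R)}^2\le C\cE$ for some $l\in\R$.
\end{lemma}

This follows from Hersch's centre of mass argument \cite{He}; compare also \cite{XY}. Details are in the Appendix. The functional $E$ is smooth on $Q+H^m(\R)$ and invariant under translations. Thus, for small $w\in H^m(\R)$ and uniformly in $l$,
\begin{equation}\label{taylor}
\begin{aligned}
2(E(Q_l+w)-E_*)&=d^2E(Q_l)[w,w]+O(\|w\|_{H^m}^3)\\
&=dE(Q_l+w)[w]+O(\|w\|_{H^m}^3).
\end{aligned}
\end{equation}

For a profile $\phi$ we write $\eps=\phi(0)-\pi$. Let $\cC(\delta)$ be the set of profiles with
\[
\phi^{(j)}(0)=0\ \text{ for }1\le j<m,\qquad|\eps|\le\delta,\qquad\cE\le\delta .
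\]
Extending such a profile by $\pi+\eps\chi(s-3)$ for $s>0$ adds $O(\eps^2)$ to its energy. So for small $\delta$, Lemma \ref{HerschLem} lets us choose $l$ such that $w=\phi-Q_l$ satisfies
\begin{equation}\label{close}
\cE+C\eps^2\ge C^{-1}\|w\|_{H^m(\R)}^2 .
\end{equation}
As before, we put $\lambda=e^l$ and $\mu=\lambda+|V(0)|+\|\tau\|$. Note that $w(0)=\eps+2\arctan\lambda$.

\begin{lemma}\label{LimitLem}
Suppose that $\phi_k\in\cC(\delta_k)$, $\delta_k\to0$ and $\|\tau_k\|\to0$. Then $\mu_k\to0$. Along a subsequence, $\lambda_k/\mu_k\to\hat\lambda\ge0$, $\tau_k/\mu_k\to\hat\tau$ weakly in $\cH$, and $v_k/\mu_k\to\hat v$ in $\cH$ and in $C^{2m-1}_{\rm loc}((-\infty,0])$. Moreover,
\begin{equation}\label{limit}
P_1\hat v=-e^{2ms}\hat\tau,\qquad\hat v^{(j)}(0)=0\ \text{ for }1\le j<m,\qquad\hat v=-2\hat\lambda e^{-s}+O(e^{2s}),
\end{equation}
and the last expansion holds for the whole jet.
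\end{lemma}

\begin{proof}
By \eqref{close}, $w_k\to0$ uniformly, and hence $\lambda_k\to0$. By Lemma \ref{LocalLem} and interpolation, the jet of $w_k$ tends to zero uniformly on $(-\infty,0]$. Thus $\mu_k\to0$, and Lemma \ref{NeckLem} applies with $\iota=1$. Since $v_k$ is bounded, \eqref{neck1} gives $|v_k|\le C\mu_ke^{-s}$ on all of $(-\infty,0]$, and $e^{-s}\in\cH$. By \eqref{neck1} and the equation $P_1v_k=-e^{2ms}\tau_k+O(|V_k|^3)$, the functions $v_k/\mu_k$ are bounded in $H^{2m}_{\rm loc}((-\infty,0])$. Compactness, dominated convergence and \eqref{neck2} complete the proof.
\end{proof}

\begin{lemma}\label{CoerciveLem}
There is $\delta_1>0$ such that, if $\phi\in\cC(\delta_1)$ and $\|\tau\|\le\delta_1$, then
\[
\mu+\|v\|\le C\big(\|\tau\|+\max\{-\eps,0\}\big).
\]
\end{lemma}

\begin{proof}
If not, Lemma \ref{LimitLem} produces a limit with
\[
\hat\tau=0,\qquad\hat v(0)\ge0,\qquad\hat\lambda+|\hat V(0)|=1.
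\]
Let $r=e^s$. By \eqref{limit}, $\hat v+2\hat\lambda/r$ is a linear combination of $r^3,r^5,\dots,r^{2m-1}$. So $r^2\p_r\hat v$ is a polynomial in $r^2$ of degree at most $m$, with constant term $2\hat\lambda$ and no linear term. It vanishes to order $m-1$ at $r=1$. Therefore
\[
r^2\p_r\hat v=2\hat\lambda(1-r^2)^{m-1}\big(1+(m-1)r^2\big)\le2\hat\lambda\quad\text{for }0<r\le1.
\]
Thus $\hat v+2\hat\lambda/r$ is non-increasing in $r$. It vanishes at $r=0$, so $\hat v\le-2\hat\lambda$ at $r=1$. This forces $\hat\lambda=0$, and then $\hat v\equiv0$, a contradiction.
\end{proof}

To build initial data we use the truncated bubble
\[
Q^\lambda=\pi+\chi\cdot(Q_{\log\lambda}-\pi).
\]
It satisfies $\|Q^\lambda-Q_{\log\lambda}\|_{H^m(\R)}+\|Q^\lambda-\pi\|\le C\lambda$.

\subsection*{Proof of Theorem \ref{ThmPoly}}
If $\delta$ is small, the profile of $u_0$ lies in $\cC(\delta_1)$, with $\eps=\alpha-\pi>0$. By \eqref{dissipation}, the solution stays in $\cC(\delta_1)$. Since $\eps\le\mu$, Lemma \ref{CoerciveLem} gives $\|\tau\|\ge\min\{\delta_1,\eps/C\}$ at all positive times. Now \eqref{dissipation} yields $T\le C\eps^{-2}$.

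By \eqref{taylor}, the profile $Q^\eps+\eps(1-\chi)$ has $\cE\le C\eps^2$. So it satisfies the hypotheses whenever $0<\eps\le\delta$ and $\delta$ is small.\qed

\section{The biharmonic flow at and below the threshold}\label{ThresholdSect}

In this section $m=2$. Near one bubble the flow is governed by the linear problem \eqref{limit}, subject to the constraint $\hat\lambda\ge0$. We find some data that violate this constraint, and other data that respect it for all time. For the former we need a test function which changes sign.

\begin{lemma}\label{TestLem}
There are $z,C_1>0$ and a smooth $h\in\cH$, taking both signs on $(-2,-1)$, with the following property. For every $\eta>0$ there is $\delta>0$ such that all $\phi\in\cC(\delta)$ satisfy
\[
\ip{\tau-zv}{h}\ge-C_1|\eps|-\eta\|\tau\|-C(\eta)\|\tau\|^2 .
\]
\end{lemma}

\begin{proof}
Let $f=(s+2)^4(s+1)^4$ on $[-2,-1]$. At both endpoints $P_1f=f''''>0$. So we can fix $z$ so large that $P_1f+ze^{4s}f>0$ on $[-2,-1]$.

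By the method of Frobenius, the equation $P_1h+ze^{4s}h=0$ has a three-dimensional space of solutions of the form $be^{-s}+ae^s+O(|s|e^{3s})$ as $s\to-\infty$. We choose a non-trivial one with $h(0)=h'(0)=0$. Integration by parts gives $\int_{-2}^{-1}h\,(P_1f+ze^{4s}f)\,ds=0$, so $h$ takes both signs on $(-2,-1)$.

For any limit as in Lemma \ref{LimitLem}, Green's formula and \eqref{limit} give
\[
\ip{\hat\tau-z\hat v}{h}=h'''(0)\hat v(0)+c_h\hat\lambda,
\]
where $c_h$ is a fixed multiple of $a$. Replacing $h$ by $-h$ if necessary, we may assume that $c_h\ge0$. Arguing by contradiction, we obtain
\[
\ip{\tau-zv}{h}\ge h'''(0)\eps-o(1)\mu
\]
for $\phi\in\cC(\delta)$ with $\|\tau\|\le\delta$, where $o(1)\to0$ as $\delta\to0$. Lemma \ref{CoerciveLem} now proves the claim for such $\phi$, with $C_1=|h'''(0)|+1$. If $\|\tau\|\ge\delta$, then $|\ip{\tau-zv}{h}|\le C(\|\tau\|+1)\le C(\eta)\|\tau\|^2$.
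\end{proof}

\subsection*{Proof of Theorem \ref{ThmCD}}
Since $h$ is negative somewhere in $(-2,-1)$, we can choose a smooth $g\le0$ which vanishes for $s\le-3$, is negative on $[-2,0]$, is constant near $0$, and satisfies
\begin{equation}\label{gchoice}
z\ip gh>C_1|g(0)|.
\end{equation}
For small $\sigma>0$, let $\phi_0=Q^{\sigma^2}+\sigma g$. Then $0\le\phi_0<\pi$ and $\eps=\sigma g(0)$. By \eqref{taylor}, $\cE\le C\sigma^2$.

Suppose that the flow from $\phi_0$ is global. By \eqref{dissipation} and \eqref{close}, $\int_0^\infty\|\tau\|^2dt\le C\sigma^2$, and $\ip vh$ is bounded. We have
\[
\frac{d}{dt}\big(e^{-zt}\ip vh\big)=e^{-zt}\ip{\tau-zv}h .
\]
Given $\eta>0$, Lemma \ref{TestLem} applies at all positive times if $\sigma$ is small. Integrating over $(0,\infty)$ gives
\[
\sigma\ip gh+O(\sigma^2)=\ip{\phi_0-\pi}h\le z^{-1}C_1|g(0)|\sigma+C\eta\sigma+C(\eta)\sigma^2,
\]
with $C$ independent of $\eta$. If we choose first $\eta$ and then $\sigma$ small, this contradicts \eqref{gchoice}.\qed

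\medskip

From now on $\eps=0$, so that $v=0$ for $s\ge0$. Let $\mathcal D$ be the space of functions $f\in H^4_{\rm loc}((-\infty,0])$ such that $f(0)=f'(0)=0$, $e^{-4s}P_1f\in\cH$, and
\[
f^\sharp:=f+2\ell e^{-s}
\]
has jet $O(e^{2s})$ as $s\to-\infty$ for some $\ell\in\R$. We extend $f$ by zero to $s>0$, so that $f^\sharp\in H^2(\R)$. Integration by parts gives $\cP_1(f^\sharp,e^{-s})=0$, and hence
\begin{equation}\label{symmetric}
\ip{e^{-4s}P_1f}{g}=\cP_1(f^\sharp,g)=\cP_1(f^\sharp,g^\sharp)\quad\text{for }f,g\in\mathcal D.
\end{equation}
Thus $e^{-4s}P_1$ is symmetric on $\mathcal D\subset\cH$, and so has at most countably many eigenvalues. We fix $\gamma\in(320,625)$ which is not one of them.

\begin{lemma}\label{QuotientLem}
Let $\delta$ be small. If $\phi\in\cC(\delta)$, $\eps=0$ and $2\cE=\gamma\|v\|^2$, then $\|\tau\|^2+\gamma\ip\tau v>0$.
\end{lemma}

\begin{proof}
Suppose that $\phi_k\in\cC(\delta_k)$ are counterexamples, with $\delta_k\to0$. Then $\|\tau_k\|\le\gamma\|v_k\|\to0$. Lemma \ref{LimitLem} gives $\hat v\in\mathcal D$ and $\hat\tau=-e^{-4s}P_1\hat v$ with
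\begin{equation}\label{quot1}
\|\hat\tau\|^2+\gamma\ip{\hat\tau}{\hat v}\le0 .
\end{equation}
By Lemma \ref{CoerciveLem}, $\mu_k\le C\|\tau_k\|\le C\|v_k\|$, so $\hat v\ne0$.

By \eqref{close}, $\|w_k\|_{H^2}\le C\|v_k\|\le C\mu_k$. We split $w_k=\chi w_k+(1-\chi)w_k$ in the second line of \eqref{taylor}. Since $v_k=O(\mu_k)$ in $C^3([-2,0])$, this gives
\[
\gamma\|v_k\|^2=2\cE_k=-\ip{\tau_k}{\chi w_k}+\cP_1(v_k,(1-\chi)w_k)+O(\mu_k^3).
\]
Now $w_k=v_k+2\arctan(\lambda_ke^{-s})$. Hence $w_k/\mu_k\to\hat v^\sharp$ in $\cH$ and in $H^2(-2,\infty)$. We divide by $\mu_k^2$ and pass to the limit. Using $P_1e^{-s}=0$ and \eqref{symmetric}, we obtain
\[
\gamma\|\hat v\|^2=\cP_1(\hat v^\sharp,\chi\hat v^\sharp)+\cP_1(\hat v^\sharp,(1-\chi)\hat v^\sharp)=-\ip{\hat\tau}{\hat v}.
\]
Together with \eqref{quot1}, this gives $\|\hat\tau+\gamma\hat v\|^2\le0$. So $\gamma$ is an eigenvalue, contrary to its choice.
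\end{proof}

\subsection*{Proof of Theorem \ref{ThmFlow}, part (2)}
For small $\sigma>0$, let
\[
\psi_0(r)=2\arctan(r/\sigma)+a_1r+a_3r^3,
\]
where $a_1=4\sigma+O(\sigma^3)$ and $a_3=-2\sigma+O(\sigma^3)$ are determined by $\psi_0(1)=\pi$ and $\p_r\psi_0(1)=0$. As $\sigma\to0$, the function $(\phi_0-Q_{\log\sigma})/\sigma$ converges in $H^2(\R)$ to the function $w_0$ which equals $4r-2r^3$ for $r\le1$ and $2/r$ for $r\ge1$. The coefficients of $d^2E(Q_l)$ are bounded, and they converge locally uniformly to those of $\cP_1$ as $l\to-\infty$. Also,
\begin{equation}\label{square}
\cP_1(f,f)=\int_\R\big((\p_s-1)(\p_s+3)f\big)^2ds\quad\text{for }f\in H^2(\R).
\end{equation}
So \eqref{taylor} gives $2\cE/\sigma^2\to\cP_1(w_0,w_0)=96+32=128$. On the other hand, $v/\sigma\to-2(1-r^2)^2/r$ in $\cH$, so $\|v\|^2/\sigma^2\to2/5$. Thus $2\cE/\|v\|^2\to320<\gamma$.

Fix a small $\delta$, and then $\sigma$ so small that $\phi_0\in\cC(\delta)$ and $2\cE<\gamma\|v\|^2$ at $t=0$. Along the flow,
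\[
\frac d{dt}\big(2\cE-\gamma\|v\|^2\big)=-2\big(\|\tau\|^2+\gamma\ip\tau v\big).
\]
Hence Lemma \ref{QuotientLem} shows that
\begin{equation}\label{trapped}
2\cE<\gamma\|v\|^2\quad\text{on }[0,T).
\end{equation}

Suppose that $T<\infty$. By \eqref{dissipation} and \eqref{trapped}, $v(t)$ converges in $\cH$ to some $v_T$, and
\[
\|v(t)-v_T\|^2\le(T-t)\cE(t)\le\tfrac\gamma2(T-t)\|v(t)\|^2 .
\]
It follows that $v_T\ne0$. Let $t_k$ be as in \eqref{concentration}, and let $\phi_k$ be the profile at time $t_k$. By \eqref{close}, $u(t_k)$ is within $C\sqrt\delta$ of $\Upsilon(2\arctan(r/\lambda_k))$ in $H^2(B)$. Since $\delta$ is small, \eqref{concentration} forces $l_k\to-\infty$. Consequently,
\[
\|v_k\|_{H^2(l_k/2,\infty)}\le C\sqrt\delta+o(1).
\]
In particular $\|v_T\|_{H^2(\R)}\le C\sqrt\delta$, and there are $s_k\in[l_k/2,l_k/4]$ with $\|v_k\|_{H^2(s_k,s_k+1)}\to0$. Cutting $v_k$ off to zero across $[s_k,s_k+1]$ and applying Lemma \ref{HerschLem}, we obtain $E(\phi_k;(-\infty,s_k))\ge E_*-o(1)$. By \eqref{trapped} and weak lower semicontinuity,
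\[
\gamma\|v_T\|^2\ge\liminf_{k\to\infty}2\cE(t_k)\ge2E(\pi+v_T)\ge(1-C\sqrt\delta)\,\cP_1(v_T,v_T).
\]
By \eqref{square}, $\cP_1(v_T,v_T)/\|v_T\|^2$ equals $\int_B|\Delta F|^2/\int_B|F|^2$ for $F=v_T\,x_1/|x|\in H^2_0(B)$. The first Dirichlet eigenvalue of $-\Delta$ on functions of this form is $j_{2,1}^2$, where $j_{2,1}>5$ is the first positive zero of the Bessel function $J_2$. So the quotient exceeds $625$. As $\gamma<625$, this is a contradiction for small $\delta$. Hence $T=\infty$.

Lemma \ref{CoerciveLem} and \eqref{trapped} give $\cE\le C\|\tau\|^2$ when $\|\tau\|\le\delta_1$, and this bound is trivial when $\|\tau\|>\delta_1$. So $\cE$ decays exponentially, and by \eqref{close} so does $\lambda$. Since $\psi(t,\lambda)$ is close to $\pi/2$, we have $\|Du(t)\|_{L^\infty}\ge1/\lambda\ge ce^{ct}$.

The last assertion of Theorem \ref{ThmFlow} follows from parts (1) and (2), the symmetry $\psi\mapsto-\psi$, and the stationary solutions of Theorem \ref{ThmStatic}.\qed

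\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{LocalLem}]
The energy controls $(e^{i\phi})'$ in $H^{m-1}(I)$, which is an algebra. So it controls $\phi'=-ie^{-i\phi}(e^{i\phi})'$ in the same space. In particular, $\phi',\dots,\phi^{(m-1)}$ are bounded.

The expression $\T(\phi)-(-1)^m\phi^{(2m)}$ is a sum of terms $b(\phi)\phi^{(j_1)}\cdots\phi^{(j_n)}$, where $b$ is bounded, $1\le j_i<2m$ and $\sum j_i\le2m$. Apart from $b(\phi)(\phi^{(m)})^2$, each term has at most one factor of order $m$ or more. Therefore
\[
\|\phi^{(2m)}\|_{L^1(I)}\le C\Big(1+\sum_{1\le j<2m}\|\phi^{(j)}\|_{L^1(I)}\Big).
\]
Interpolation bounds $\phi'$ in $W^{2m-1,1}(I)$, and hence in $C^{2m-2}(I)$. The equation then bounds $\phi^{(2m)}$ in $L^2(I)$.

In the second statement, the energy on unit intervals tends to zero. So $\phi'$ and $\sin\phi$ tend to zero in $L^2$ on these intervals, and the claim follows by interpolation.
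\end{proof}

\begin{proof}[Proof of Lemma \ref{TouchLem}]
By symmetry we may assume that $p(s_0)>0$. At $s_0$ we set
\[
\rho=\frac A{p^2}\in(0,1],\qquad x=\frac{\sin\phi\cos\phi}p,\qquad y=\frac{\phi''}p,\qquad Z=\frac{\phi'''}p .
\]
Then $\sin^2\phi=(1-\rho)p^2$, and so $(1-\rho)^2p^2=1-\rho-x^2$. At $s_0$ the function $G=A/p$ satisfies $G'=\theta G$ and $G''\le\theta^2G$. Differentiating $p^2-\sin^2\phi=pG$ once and twice, and dividing by $p^2$, we find
\begin{gather*}
2(y-x)=\rho(y+\theta),\\
2y(y-x)+2Z-2+4\sin^2\phi\le\rho(Z+2\theta y+\theta^2).
\end{gather*}
Hence
\[
(2-\rho)Z+\rho(y^2-\theta y-\theta^2)-2+4(1-\rho)p^2\le0 .
\]
By \eqref{ham},
\[
Z=\frac H{p^2}+\tfrac12y^2+\tfrac12+\tfrac92\rho+(3\rho-\tfrac32)p^2 .
\]
Substituting this, we obtain
\[
-(2-\rho)\frac H{p^2}\ge(1+\tfrac\rho2)y^2-\rho\theta y-\rho\theta^2-1+\tfrac{17}2\rho-\tfrac92\rho^2+(1+\tfrac72\rho-3\rho^2)p^2 .
\]
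The last term is at least $(1-\rho)^2p^2=1-\rho-x^2$, and $x=y-\frac\rho2(y+\theta)$. So the right-hand side is at least
\[
\rho\Big(\tfrac32y^2-\tfrac\rho4(y+\theta)^2-\theta^2+\tfrac{15}2-\tfrac92\rho\Big)
\ge\rho\Big(\tfrac54y^2-\tfrac12\theta y-\tfrac54\theta^2+3\Big)
\ge\rho\big(3-\tfrac{13}{10}\theta^2\big).
\]
For $\theta=5/4$ this equals $\frac{31}{32}\rho$. Multiplying by $p^2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{HerschLem}]
Let $\omega=(\cosh s)^{-2m}$. Stereographic projection transforms $(-\Delta)^m$ on $\R^{2m}$ into the operator on $S^{2m}$ which acts on spherical harmonics of degree $j$ as multiplication by $\Lambda_j=j(j+1)\cdots(j+2m-1)$; see \cite{Be}. Thus the problem $P_kf=\Lambda\omega f$ has the simple eigenvalues $\Lambda_j$, $j\ge k$. The eigenfunctions for $\Lambda_1=(2m)!$ are $\sin Q$ when $k=1$ and $\cos Q$ when $k=0$. Those for $\Lambda_0=0$ are the constants. In particular $2E_*=\Lambda_1\int\omega$, which is the first assertion.

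By the intermediate value theorem, we may translate $\phi$ so that $\int\omega\cos\phi=0$. We decompose orthogonally in $L^2(\omega\,ds)$:
\[
\sin\phi=a_1\sin Q+f,\qquad\cos\phi=a_0\cos Q+g .
\]
Both $f$ and $g$ involve only degrees $j\ge2$. Since $\sin^2\phi+\cos^2\phi=1$,
\[
2\cE=\cP_1(f,f)+\cP_0(g,g)-\Lambda_1\int\omega(f^2+g^2)\ge\Big(1-\frac{\Lambda_1}{\Lambda_2}\Big)\big(\cP_1(f,f)+\cP_0(g,g)\big).
\]
Hence $\cE\ge0$ and $\|f\|_{H^m(\R)}+\|g\|_{H^m(-3,3)}\le C\sqrt\cE$.

Now let $\cE$ be small. Evaluating $\sin^2\phi+\cos^2\phi=1$ at $s=0$ and at $s=1$ shows that $|a_1|$ and $|a_0|$ are $1+O(\sqrt\cE)$. So $|\sin\phi|<1/2$ for $|s|\ge2$. Therefore
\[
\phi=\arcsin(\sin\phi)\ \text{ for }s\le-2,\qquad\phi=\pi-\arcsin(\sin\phi)\ \text{ for }s\ge2 .
\]
On $(-3,3)$, $\phi$ is within $C\sqrt\cE$ in $H^m$ of one of the functions $j\pi\pm Q$. The values at $s=\pm2$ show that this function is $Q$. Thus $a_1>0$ and $\|\sin\phi-\sin Q\|_{H^m(\R)}\le C\sqrt\cE$. The two formulas above now give the required estimate on $\{|s|\ge2\}$.
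\end{proof}

\begin{thebibliography}{99}

\bibitem{AN}
S.~Agmon and L.~Nirenberg.
Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space.
{\em Comm. Pure Appl. Math.}, 20:207--229, 1967.

\bibitem{Be}
W.~Beckner.
Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality.
{\em Ann. of Math. (2)}, 138:213--242, 1993.

\bibitem{CD}
K.-C. Chang and W.Y. Ding.
A result on the global existence for heat flows of harmonic maps from $D^2$ into $S^2$.
In {\em Nematics (Orsay, 1990)}, pages 37--47. Kluwer, Dordrecht, 1991.

\bibitem{CDY}
K.-C. Chang, W.Y. Ding, and R.~Ye.
Finite-time blow-up of the heat flow of harmonic maps from surfaces.
{\em J. Differential Geom.}, 36:507--515, 1992.

\bibitem{CL}
J.~Chen and Y.~Li.
Homotopy classes of harmonic maps of the stratified 2-spheres and applications to geometric flows.
{\em Adv. Math.}, 263:357--388, 2014.

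\bibitem{Co}
M.K. Cooper.
Critical $O(d)$-equivariant biharmonic maps.
{\em Calc. Var. Partial Differential Equations}, 54, 2015. arXiv:1309.2330; statements are numbered as in the arXiv version.

\bibitem{GK}
V.A. Galaktionov and J.R. King.
Composite structure of global unbounded solutions of nonlinear heat equations with critical Sobolev exponents.
{\em J. Differential Equations}, 189:199--233, 2003.

\bibitem{Ga}
A.~Gastel.
The extrinsic polyharmonic map heat flow in the critical dimension.
{\em Adv. Geom.}, 6:501--521, 2006.

\bibitem{He}
J.~Hersch.
Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
{\em C. R. Acad. Sci. Paris S\'er. A-B}, 270:A1645--A1648, 1970.

\bibitem{HLLW}
T.~Huang, L.~Liu, Y.~Luo, and C.~Wang.
Heat flow of extrinsic biharmonic maps from a four dimensional manifold with boundary.
{\em J. Elliptic Parabol. Equ.}, 2:1--26, 2016. arXiv:1604.06075.

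\bibitem{Ki}
T.~Kim.
No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions.
arXiv:2608.22447, 2026.

\bibitem{LY}
L.~Liu and H.~Yin.
On the finite time blow-up of biharmonic map flow in dimension four.
arXiv:1401.6274, 2014.

\bibitem{Mo}
L.~Modica.
A gradient bound and a Liouville theorem for nonlinear Poisson equations.
{\em Comm. Pure Appl. Math.}, 38:679--684, 1985.

\bibitem{QT}
J.~Qing and G.~Tian.
Bubbling of the heat flows for harmonic maps from surfaces.
{\em Comm. Pure Appl. Math.}, 50:295--310, 1997.

\bibitem{To}
P.~Topping.
Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow.
{\em Ann. of Math. (2)}, 159:465--534, 2004.

\bibitem{XY}
X.~Xu and P.C. Yang.
Conformal energy in four dimension.
{\em Math. Ann.}, 324:731--742, 2002.

\bibitem{Yi}
H.~Yin.
Higher order neck analysis of harmonic maps and its applications.
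arXiv:1904.07354, 2019.

\end{thebibliography}
\end{document}
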